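\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Additive twists with a fixed denominator]{Central values of additive twists with a fixed denominator: all moments and a complete asymptotic expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

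\begin{abstract}
Let $f$ be a holomorphic cusp form of even weight $k$ and arbitrary level. We prove that, for each individual denominator $c$, every cumulant of the central values $L(f,a/c,k/2)$, $a\in(\Z/c\Z)^\times$, is a linear function of $\log c$ up to an error $O(c^{-\delta/\log\log c})$. This determines all moments with all their lower order terms, and it refines the normal law to an asymptotic expansion of arbitrary order. As an application we evaluate the wide moments of $L(f\otimes\chi,1/2)$ for a single prime modulus.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the distribution of the central values of the additive twists of a cusp form when the denominator of the twist is fixed and only the numerator varies. In weight two these values are modular symbols. In any weight they are related by a finite Fourier transform to the central values of the twists by Dirichlet characters.

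Mazur and Rubin \cite{MR} conjectured that the modular symbols of denominator $c$ become normally distributed as $c\to\infty$, with a variance that is a linear function of $\log c$ up to $o(1)$. On average over $c$, the normal law was proved by Petridis and Risager \cite{PR} in weight two and by Nordentoft \cite{No} in every even weight, together with asymptotic formulas for the moments. Dynamical proofs were given by Lee and Sun \cite{LS}, Bettin and Drappeau \cite{BD}, and Bettin, Drappeau and Lee \cite{BDL}. The last of these treats general Fuchsian groups and gives the optimal rate of convergence.

Less is known for an individual denominator. Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and Sawin \cite[Theorem 9.2]{BFK} evaluated the variance for prime $c$. Recently Kim and Lee \cite{KL} proved the normal law in weight two for all $c\to\infty$, and obtained the leading term of the variance. They discard a segment around the midpoint of the geodesic from $\infty$ to $a/c$. This segment does not affect the limit law, but it contributes to the lower order terms. We show that it is asymptotically independent of the two ends of the geodesic taken together, and we deduce all the lower order terms.

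\subsection{Statement of results}
Let $f(z)=\sum_{n\ge1}a_f(n)e^{2\pi inz}$ be a non-zero cusp form of even weight $k$ for $\Gamma_0(q)$. For rational $r$, the series
$$L(f,r,s)=\sum_{n\geq1}a_f(n)e^{2\pi inr}n^{-s}$$
continues to an entire function of $s$. As in \cite{No} we put
$$C_f=\frac{(4\pi)^k\|f\|^2}{(k-1)!\,\vol(\Gamma_0(q))},$$
where $\|f\|$ is the Petersson norm. We write $\E_c$ for the average over $a\in(\Z/c\Z)^\times$, and $d\mathcal N(z)=(2\pi)^{-1}e^{-|z|^2/2}dx\,dy$ for the standard Gaussian measure on $\C=\R^2$.

\begin{thm}\label{main}
There are real polynomials $P_1,P_2,\ldots$ on $\R^2$ with $\deg P_j\le 3j$, depending only on $f$ and $\gcd(c,q)$, such that the following holds. For every $J\ge1$, every Schwartz function $h$ on $\C$ and every integer $c\ge3$,
$$\E_c\,h\bigg(\frac{L(f,a/c,k/2)}{(C_f\log c)^{1/2}}\bigg)=\int_\C h(z)\bigg(1+\sum_{j=1}^{J-1}\frac{P_j(z)}{(\log c)^{j/2}}\bigg)d\mathcal N(z)+O_{f,h,J}\big((\log c)^{-J/2}\big).$$
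\end{thm}

\begin{remark}
The case $J=1$ implies the normal law for each denominator and every even weight. Averaging over $c\equiv0\pmod q$ then recovers \cite[Theorem 1.1]{No}. The general form of our result, Theorem \ref{general} below, also covers several forms at once, of possibly different weights. Unlike \cite{No} and \cite{BDL}, we need the group to be a congruence group.
\end{remark}

\begin{remark}
Some smoothness of $h$ is necessary. For a newform of weight two with rational coefficients the values lie in a lattice, so the probability of a box jumps by $\gg(\log c)^{-1/2}$ as the box moves.
\end{remark}

\subsection{Moment calculations}
Theorem \ref{main} is deduced from estimates for the cumulants that are uniform in their order. For a fixed order these give the following result.

\begin{thm}\label{moments}
Let $m,n\ge0$. There is a polynomial $Q_{m,n}$ of degree at most $(m+n)/2$, depending only on $f$ and $\gcd(c,q)$, and there is $\delta=\delta(m+n,q)>0$, such that for all $c\ge3$
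$$\E_c\,L(f,a/c,k/2)^m\,\overline{L(f,a/c,k/2)}^{\,n}=Q_{m,n}(\log c)+O_{f,m,n}\big(c^{-\delta/\log\log c}\big).$$
The polynomial $Q_{n,n}$ has degree $n$ and leading coefficient $(2C_f)^nn!$.
\end{thm}

To our knowledge, no formula with its lower order terms was previously available for an individual $c$ when $m+n\ge3$.

\begin{remark}
One expects an error term $O(c^{-\delta})$, and we fall short of this. Our method saves a power of the number of divisors of an auxiliary integer of size $c^{O(1)}$, so it is limited by the divisor bound. Power savings are known on average over $c$ \cite{No}, and for the variance when $c$ is prime \cite{BFK}. We also do not prove the optimal rate of convergence for boxes, or a local limit theorem.
\end{remark}

\subsection{Applications to automorphic $L$-functions}
Nordentoft used his moment formulas to evaluate certain wide moments of twisted $L$-functions on average over the modulus. Theorem \ref{moments} removes that average. Let $\tau(\chi)$ denote the Gauss sum, and normalize $L(f\otimes\chi,s)$ to have central point $1/2$.

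\begin{cor}\label{wide}
Let $f$ be a normalized newform, let $m,n\ge0$ with $m+n\geq1$, and let $p\nmid 2q$ be prime. Then
\begin{multline*}
\frac1{(p-1)^{m+n}}\sum_{\chi_1\cdots\chi_{m+n}=1}(\chi_1\cdots\chi_n)(-1)\prod_{i=1}^{m+n}\tau(\overline{\chi_i})L(f\otimes\chi_i,1/2)\\
=Q_{m,n}(\log p)+O_{f,m,n}\big(p^{-\delta/\log\log p}\big),
\end{multline*}
where the $\chi_i$ run through the primitive characters modulo $p$.
\end{cor}

\section{Method of proof}
Throughout, $\ell=\log c$. We assume that $c$ is large in terms of $q$, and in terms of $f$ where $f$ occurs.

\subsection{The strategy of proof}
The value $L(f,a/c,k/2)$ is the integral of a fixed function along the geodesic from $\infty$ to $a/c$. We measure time from the midpoint $a/c+i/c$, so that essentially only times in $[-\ell,\ell]$ contribute. The cumulants are then integrals of correlations along the geodesic. If these correlations factor across every long gap in time, the cumulants are linear in $\ell$. This passage from multiple mixing to cumulants is standard; see for instance \cite{BG}.

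Observations made well before the midpoint vary slowly with $a$. Observations made well after it vary slowly with the inverse of $a$ modulo $c$. Kim and Lee showed that two such functions $F$ and $F'$ are nearly independent. An observation $\Phi$ near the midpoint is of neither type, and the main problem is to bound $\E_c\,F\Phi F'$ when $\Phi$ has mean zero.

We regard this average as a bilinear form on a bipartite graph. The edges are the residues $a$, weighted by $\Phi$, and the vertices are short progressions in $a$ or in its inverse. As in the study of signed graphs \cite{BL}, we bound its norm by a trace. If we drop the condition that paths close up, we lose a factor $c$, but the successive weights along a path become essentially independent.

To recover the factor $c$ we use the symmetry $a\mapsto da$. It turns one large correlation into many, and products of these, arranged in a cube, give a very large family of correlations. The bounds for Hecke operators show that such a family cannot exist. The same symmetry underlies the applications of the joinings theorem of Einsiedler and Lindenstrauss \cite{EL} to rational points on horocycles \cite{ELS,BM}, and those works suggested its use here. We need a rate, and we do not use measure classification.

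The steps are as follows.
\begin{center}
\fbox{\parbox{0.82\textwidth}{\centering
Mixing and bounds for Hecke operators\\
$\downarrow$ {\small trace inequality and amplification}\\
Independence of the midpoint from both ends\\
$\downarrow$ {\small decorrelation of modular inverses}\\
Cumulants of order up to $\ell^{1/6}$\\
$\downarrow$ {\small Fourier inversion}\\
Asymptotic expansion of the distribution}}
\end{center}

Section \ref{back} collects the background. Section \ref{mid} proves the estimate for the midpoint. Section \ref{central} deduces Theorems \ref{main} and \ref{moments}, and Section \ref{app} proves Corollary \ref{wide}.

\section{Background: Geodesics, mixing and Hecke operators}\label{back}
Let $G=\mathrm{PSL}_2(\R)=\mathrm{GL}_2^+(\R)/\R^\times$ and $\Gamma=\mathrm{PSL}_2(\Z)$. Put
$$u(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\quad v(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix},\quad g_s=\begin{pmatrix}e^{-s/2}&0\\0&e^{s/2}\end{pmatrix},\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
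Then
\begin{equation}\label{comm}
\begin{gathered}
g_{-s}u(r)g_s=u(re^s),\qquad g_{-s}v(r)g_s=v(re^{-s}),\\
wg_s=g_{-s}w,\qquad wu(r)=v(-r)w.
\end{gathered}
\end{equation}
Lipschitz constants refer to a fixed Riemannian metric on $G$ that is left invariant and right $\mathrm{SO}(2)$-invariant. If a bounded function $F$ is left invariant under a congruence subgroup, $\av F$ denotes its mean for the invariant probability measure. This mean is unchanged by right translations, and by left translations by $\mathrm{GL}_2^+(\Q)$.

\subsection{Additive twists as geodesic integrals}
Let $\Ht(x)=\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma xi)$. Let $\mathcal C$ be the set of $1$-Lipschitz functions $\psi$ on $\Gamma_0(q)\backslash G$ with $|\psi|\le\min(1,1/\Ht)$. We define
$$x_a=u(a/c)g_\ell=\begin{pmatrix}1&a\\0&c\end{pmatrix},\qquad S_\psi(a/c)=\int_\R\psi(x_ag_s)\,ds.$$
For a function $Z$ on $G$ that is left invariant under $u(1)$, we abbreviate $\E_cZ(x_a)$ to $\E_cZ$.

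The function $\psi_f(x)=(2\pi)^{k/2}((k/2-1)!)^{-1}(f|_kx)(i)$ is a multiple of an element of $\mathcal C$, because $f$ is cuspidal. It has mean zero, because it transforms by a non-trivial character of $\mathrm{SO}(2)$. The Mellin transform of $y\mapsto f(a/c+iy)$ gives
\begin{equation}\label{period}L(f,a/c,k/2)=S_{\psi_f}(a/c).\end{equation}

Let $a^*\in[1,c)$ satisfy $aa^*\equiv-1\pmod c$, and let $\gamma_a\in\Gamma$ have first column $(a,c)$ and bottom row $(c,-a^*)$. Matrix multiplication shows that $x_a=\gamma_ax_{a^*}w$. Hence
\begin{equation}\label{flip}
x_ag_s=u(a/c)g_{\ell+s}=\gamma_a\,u(a^*/c)\,g_{\ell-s}\,w.
\end{equation}
In particular, for $\psi\in\mathcal C$,
\begin{equation}\label{decay}|\psi(x_ag_s)|\le\min(1,e^{\ell-|s|}).\end{equation}

\subsection{Mixing}
Selberg's spectral gap \cite{Se} and the resulting decay of matrix coefficients \cite{Ra} give an absolute constant $0<\kappa\le1/4$ with the following property. If $F,F'$ are $\Gamma(M)$-invariant, bounded by $1$ and $\Lambda$-Lipschitz with $\Lambda\ge1$, then
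\begin{equation}\label{mix}
\av{F\cdot F'(\cdot\,g_D)}=\av F\av{F'}+O(\Lambda^2e^{-\kappa D})\qquad(D\ge0),
\end{equation}
uniformly in $M$.

We need this for less regular functions. Call $F$ \emph{$\Lambda$-forward} if $|F|\le1$ and both $|F(xv(r))-F(x)|$ and $|F(xg_r)-F(x)|$ are at most $\Lambda|r|$ for all $x,r$. Call it \emph{$\Lambda$-backward} if the same holds with $u$ in place of $v$. Suppose $\psi_1,\ldots,\psi_n$ are $\Lambda$-Lipschitz and bounded by $1$. By \eqref{comm}, the product $\prod_i\psi_i(xg_{s_i})$ is $O(n\Lambda)$-forward if all $s_i\ge0$, and $O(n\Lambda)$-backward if all $s_i\le0$.

\begin{lemma}\label{mixing}
The estimate \eqref{mix} remains true if $F$ is $\Lambda$-backward and $F'$ is $\Lambda$-forward.
\end{lemma}
\begin{proof}
Fix a smooth probability density $\omega$ on $[-1,1]$ of compact support in the interior, and put $F_1'(x)=\int F'(xu(r))\omega(r)dr$. For small $y$ we have
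$$v(y)u(r)=u\Big(\frac r{1+ry}\Big)\,g_{2\log(1+ry)}\,v\Big(\frac y{1+ry}\Big),\qquad g_yu(r)=u(re^{-y})g_y.$$
A change of variable in $r$ therefore shows that $F_1'$ is $O(\Lambda)$-Lipschitz along $v$ and $g$. It is $O(1)$-Lipschitz along $u$, so it is $O(\Lambda)$-Lipschitz. Since
$$\av{F\cdot F'(\cdot\,g_Du(r))}=\av{F(\cdot\,u(-re^{-D}))\,F'(\cdot\,g_D)},$$
replacing $F'$ by $F_1'$ changes the left side of \eqref{mix} by $O(\Lambda e^{-D})$. In the same way we replace $F$ by its smoothing along $v$. The means are unchanged, and \eqref{mix} applies.
\end{proof}

\subsection{Hecke operators and dilations}
Let $T_n$ be the Hecke operator of the double coset of $\mathrm{diag}(1,n)$, normalized as an average. By \cite{COU} and \cite{KS}, on functions of mean zero in $L^2(\Gamma_0(M)\backslash G)$ we have $\|T_p\|\le2p^{-1/4}$ for primes $p\nmid M$. At level one we have $\|T_n\|\ll n^{-1/4}$ for all $n$.

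For an integer $d\ge1$ let $\delta_d=\mathrm{diag}(d,1)$ and $(d\cdot F)(x)=F(\delta_dx\delta_d^{-1})$. If $F$ is $\Gamma_0(M)$-invariant, then $d\cdot F$ is $\Gamma_0(dM)$-invariant. Since $\delta_dx_a\delta_d^{-1}=x_{da}$,
\begin{equation}\label{inv}\E_c(d\cdot F)=\E_cF\qquad\text{if }\gcd(d,c)=1.\end{equation}
Let $F,F'$ be $\Gamma_0(M)$-invariant and bounded by $1$, and let $d,d'$ be squarefree and coprime to $M$. Put $n=dd'/\gcd(d,d')^2$. Then $\av{(d\cdot F)(d'\cdot F')}$ is a matrix coefficient of $T_n$ between right translates of $F$ and $F'$, so
\begin{equation}\label{hecke}
\big|\av{(d\cdot F)(d'\cdot F')}-\av F\av{F'}\big|\le\prod_{p\mid n}2p^{-1/4}.
\end{equation}

Let $\Omega\subset\Gamma_0(M)\backslash G$ be the image of the integer matrices of determinant $c$ with coprime entries. It is the full preimage of a Hecke orbit at level one. It is permuted by $\Gamma$ acting on the right, and $|\Omega|\le c\ell M^2$. If $W$ is $\Gamma_0(M)$-invariant, $O(1)$ in size and $\Lambda$-Lipschitz with $\Lambda\geq1$, then
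\begin{equation}\label{points}
|\Omega|^{-1}\sum_{x\in\Omega}W(x)=\av W+O(\Lambda c^{-1/10}).
\end{equation}
Indeed, the left side is $T_cW_1(1)$, where $W_1$ is the average of $W$ down to level one. The function $T_cW_1$ is $\Lambda$-Lipschitz. Averaging it over a ball of radius $\rho$ gives the error $O(\Lambda\rho+\rho^{-3/2}c^{-1/4})$, and we take $\rho=c^{-1/10}$.

\subsection{Decorrelation of modular inverses}
We quote the following result. Its proof adapts work of Shkredov \cite{Sh} and uses Zhang's flattening theorem \cite{Zh}.

\begin{thm}[{Kim and Lee \cite[Theorem D]{KL}}]\label{KimLee}
Fix $q\ge1$ and $0<\vartheta<1$. Let $F$ and $F'_b$, for $b\in\Z/q\Z$, be functions on $\R/\Z$ that are bounded by $1$ and have total variation $O(c^\vartheta)$. Then, for some $\delta=\delta(q,\vartheta)>0$,
$$\E_c\big[F(a/c)F'_{a^*}(a^*/c)\big]=\E_c\big[F(a/c)\big]\,\E_c\big[F'_{a^*}(a^*/c)\big]+O(c^{-\delta}).$$
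\end{thm}

\section{Independence of the midpoint}\label{mid}
In this section implied constants are absolute, and
\begin{equation}\label{par}
1\le n\le\ell^{1/6},\qquad\Delta=\frac\ell{200(n+1)},\qquad0\le R\le\frac\ell{100}-\Delta.
\end{equation}

\begin{thm}\label{key}
Let $\Phi(x)=\prod_{i\in I}\psi_i(xg_{s_i})$, where $|I|\le n$, $\psi_i\in\mathcal C$ and $|s_i|\le R$. Let $F,F'$ be $\Gamma_0(q)$-invariant functions, bounded by $1$, such that for all $x,r$
\begin{equation}\label{slow}
|F(xu(r))-F(x)|+|F'(xv(r))-F'(x)|\le\ell e^{-R-\Delta}|r|.
\end{equation}
Then there is an absolute constant $\delta>0$ such that
$$\E_c\big[F\,(\Phi-\av\Phi)\,F'\big]\ll\exp\Big(-\frac{\delta\ell}{n^4\log\ell}\Big).$$
\end{thm}

\subsection{A trace inequality}
\begin{lemma}\label{trace}
Let $\mathcal U,\mathcal V,Y$ be finite sets and let $\m$ be a probability measure on $Y$. Let $\mu\colon\mathcal U\times Y\times\mathcal V\to[0,\infty)$ satisfy
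$$\sum_\beta\mu(\alpha,y,\beta)\le\m(y),\qquad\sum_\alpha\mu(\alpha,y,\beta)\le\m(y)$$
for all values of the free variables. Let $K\geq2$ be even, and let $\Theta$ be a random function on $Y$ such that
\begin{equation}\label{pos}
\E\,\Theta(y_1)\overline{\Theta(y_2)}\cdots\Theta(y_{K-1})\overline{\Theta(y_K)}\ge0\qquad\text{for all }y_1,\ldots,y_K.
\end{equation}
Then the matrix $\mathcal T(\alpha,\beta)=\sum_y\mu(\alpha,y,\beta)\Theta(y)$ satisfies
$$\E\|\mathcal T\|^K\le|\mathcal U|\;\E\Big|\sum_y\m(y)\Theta(y)\Big|^K,$$
where $\|\cdot\|$ is the operator norm on $\ell^2$.
\end{lemma}
\begin{proof}
We have $\|\mathcal T\|^K\le\operatorname{tr}(\mathcal T\mathcal T^*)^{K/2}$. In the expansion of this trace, the coefficient of $\Theta(y_1)\overline{\Theta(y_2)}\cdots\overline{\Theta(y_K)}$ is
$$\sum_{\alpha_i,\beta_i}\mu(\alpha_1,y_1,\beta_1)\mu(\alpha_2,y_2,\beta_1)\mu(\alpha_2,y_3,\beta_2)\cdots\mu(\alpha_1,y_K,\beta_{K/2}).$$
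Replace the last $\alpha_1$ by a free variable and sum from right to left. This bounds the coefficient by $|\mathcal U|\prod_i\m(y_i)$. By \eqref{pos} we may insert this bound after taking expectations.
\end{proof}

\subsection{Horocycle averages at Hecke points}
Put $H=\lceil e^{R+\Delta/2}\rceil$. The next lemma is a variance estimate of the kind used in \cite{Ve}.

\begin{lemma}\label{blocks}
Let $M\le e^{\Delta/4}$ and $\Lambda\ge1$. Let $\theta$ be a $\Gamma_0(M)$-invariant function such that $\theta(\cdot\,g_R)$ is $\Lambda$-forward and $\theta(\cdot\,g_{-R})$ is $\Lambda$-backward. Then
$$\sum_{x\in\Omega}\Big|\frac1H\sum_{0\le h<H}\theta(xu(Mh))-\av\theta\Big|\ll c\ell M^2\Lambda e^{-\kappa\Delta/2}.$$
The same holds with $v$ in place of $u$.
\end{lemma}
\begin{proof}
Put $B=\theta(\cdot\,g_R)$. For $|r|\ge1$ we have $u(r)=v(1/r)\,w\,g_{2\log|r|}\,v(1/r)$. Since $B$ is $\Lambda$-forward,
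$$\av{B(\cdot\,u(r))\overline B}=\av{\overline{B(\cdot\,w^{-1})}\,B(\cdot\,g_{2\log|r|})}+O(\Lambda/|r|).$$
The function $B(\cdot\,w^{-1})$ is $\Lambda$-backward. By Lemma \ref{mixing} the right side is $|\av\theta|^2+O(\Lambda^2|r|^{-2\kappa})$. This estimate is trivial for $0<|r|<1$.

Let $W(x)$ be the square of the summand in the lemma. Expand the square and apply the last estimate with $r=M(h-h')e^{-R}$ for $h\ne h'$. This gives
$$\av W\ll H^{-1}+\Lambda^2(He^{-R})^{-2\kappa}\ll\Lambda^2e^{-\kappa\Delta}.$$
The Lipschitz constant of $W$ is $\ll\Lambda e^R(MH)^2\ll\Lambda c^{3/100}$, by \eqref{par}. So \eqref{points} shows that the average of $W$ over $\Omega$ is also $\ll\Lambda^2e^{-\kappa\Delta}$, and the Cauchy--Schwarz inequality proves the first claim. The second follows by applying the first to $\theta(\cdot\,w)$.
\end{proof}

\subsection{Amplification}
Let $\delta_1>0$ be a small absolute constant, to be fixed in Section \ref{end}. Let $\lambda=\delta_1\Delta/n$, let $K$ be the least even integer that is at least $8\ell/\lambda$, and put
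$$N=\Big\lfloor\frac\lambda{2\log\ell}\Big\rfloor,\qquad\rho_0=2e^{-N/(3K)},\qquad\rho_i=\rho_0^{2^i}.$$
Then
\begin{equation}\label{rho}
\lambda\asymp\frac\ell{n^2},\qquad\log\frac1{\rho_0}\asymp\frac\ell{n^4\log\ell}\gg\frac{\ell^{1/3}}{\log\ell}.
\end{equation}
Let $j\geq1$ be minimal with $\rho_j\le e^{-\lambda}$. Thus $\rho_j>e^{-2\lambda}$ and $2^{j+1}\le\ell$.

Let $Q_0$ be a product of $N$ distinct primes in $[\ell,\ell^2]$ that do not divide $cq$. Such primes exist because $cq$ has $O(\ell)$ prime factors, and we have $Q_0\le e^\lambda$. Given pairs of primes $p_1,p_1',\ldots,p_i,p_i'$ and a function $Z$ on $G$, define the random function
\begin{equation}\label{cube}
Z^{(i)}=\prod_\nu(\nu d_\nu\cdot Z)\,\overline{(\nu d'_\nu\cdot Z)}.
\end{equation}
Here $\nu$ runs through the $2^i$ products containing one prime from each pair, and all the $d_\nu,d_\nu'$ are independent uniformly random divisors of $Q_0$. We write $\E$ for the expectation over these divisors. Note that $Z^{(i)}$ is the product of $p_i\cdot Z^{(i-1)}$ and an independent copy of $p_i'\cdot Z^{(i-1)}$.

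\begin{lemma}\label{amp}
Put $\Phi^\circ=(\Phi-\av\Phi)/2$ and $Z=F\Phi^\circ F'$. Suppose that $|\E_cZ|\ge2\rho_0^{1/4}$. Then there are distinct primes $p_1,p_1',\ldots,p_j,p_j'$, not dividing $cqQ_0$, such that $M=qQ_0\prod_ip_ip_i'\le e^{26\lambda}$ and
$$\E\,\E_cZ^{(j)}\ge2\rho_j^{1/2},\qquad\big(\E|\av{\Phi^{\circ(j)}}|^K\big)^{1/K}\le\rho_j/2.$$
\end{lemma}
\begin{proof}
Put $z_i=\E Z^{(i)}$ and $b_i=(\E|\av{\Phi^{\circ(i)}}|^K)^{1/K}$. We have $z_0=|\E(d\cdot Z)|^2$, where $d$ is a random divisor of $Q_0$, and $z_i=(p_i\cdot z_{i-1})(p_i'\cdot z_{i-1})$. So $0\le z_i\le1$. We show by induction that the primes can be chosen so that $\E_cz_i\ge2\rho_i^{1/2}$ and $b_i\le\rho_i/2$.

For $i=0$, \eqref{inv} gives $\E_cz_0\ge|\E_cZ|^2\geq 2\rho_0^{1/2}$. Since $\av{\Phi^\circ}=0$, \eqref{hecke} gives
$$b_0^K\le\prod_{p\mid Q_0}\frac{1+(2p^{-1/4})^K}2\le(2/3)^N\le(\rho_0/2)^K.$$

Now let $i\ge1$. Put $X_i=256\rho_i^{-2}$, and let $\mathcal P_i$ be the set of primes in $(X_i,2X_i]$ that do not divide $cq$. By \eqref{rho} these primes exceed all those used earlier, and $|\mathcal P_i|\ge\rho_i^{-1}$. By \eqref{inv} and the Cauchy--Schwarz inequality,
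$$\frac1{|\mathcal P_i|^2}\sum_{p,p'\in\mathcal P_i}\E_c\big[(p\cdot z_{i-1})(p'\cdot z_{i-1})\big]\ge(\E_cz_{i-1})^2\ge4\rho_i^{1/2}.$$
The terms with $p=p'$ contribute at most $\rho_i$. Hence some pair $p_i\ne p_i'$ gives $\E_cz_i\ge2\rho_i^{1/2}$. By \eqref{hecke}, independence and Minkowski's inequality,
$$b_i\le b_{i-1}^2+4X_i^{-1/2}\le\rho_i/4+\rho_i/4.$$
This completes the induction. Finally $p_ip_i'\le\rho_i^{-6}$, so $M\le qe^\lambda\rho_j^{-12}\le e^{26\lambda}$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{end}
By \eqref{rho} it is enough to derive a contradiction from $|\E_cZ|\ge2\rho_0^{1/4}$. Take the primes and the level $M$ from Lemma \ref{amp}, and put $\eps=e^{-3\lambda}$. All the functions below are $\Gamma_0(M)$-invariant. We have $M\le e^{\Delta/4}$ if $\delta_1$ is small.

\emph{Step 1: discretizing the midpoint.} For $d\mid M/q$, the function $d\cdot\psi_i$ is $O(M)$-Lipschitz and is bounded by $M^2/\Ht$. Cover the part of $\Gamma_0(M)\backslash G$ where $\Ht\le M^2/\eps$ by $T\le e^{O(\lambda)}$ balls of radius $\eps/M$. Choose a partition of unity $\omega_0,\ldots,\omega_T$ with Lipschitz constants $e^{O(\lambda)}$, where $\omega_0$ vanishes on these balls and the other $\omega_t$ are supported in their doubles. Then every $d\cdot\psi_i$ oscillates by $O(\eps)$ on the support of each $\omega_t$. Pick a point $x^{(t)}$ in that support.

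For $y\in Y=\{0,\ldots,T\}^I$ define
\begin{gather*}
\theta_y(x)=\prod_{i\in I}\omega_{y_i}(xg_{s_i}),\qquad\m(y)=\av{\theta_y},\\
\Phi_d(y)=\frac12\Big(\prod_{i\in I}(d\cdot\psi_i)(x^{(y_i)})-\av\Phi\Big),\qquad\Theta(y)=\prod_\nu\Phi_{\nu d_\nu}(y)\overline{\Phi_{\nu d_\nu'}(y)},
\end{gather*}
with $\nu,d_\nu,d'_\nu$ as in \eqref{cube} for $i=j$. Then $\sum_y\theta_y=1$ and $|\Theta|\le1$. Since $\delta_d$ commutes with $g_s$, and \eqref{cube} has at most $\ell$ factors,
\begin{equation}\label{disc}
\Phi^{\circ(j)}(x)=\Theta(y)+O(\ell^2\eps)\qquad\text{whenever }\theta_y(x)>0.
\end{equation}
In particular $\sum_y\m(y)\Theta(y)=\av{\Phi^{\circ(j)}}+O(\ell^2\eps)$. Condition \eqref{pos} holds, because its left side equals
$$\prod_\nu\Big|\E\,\Phi_{\nu d}(y_1)\overline{\Phi_{\nu d}(y_2)}\cdots\overline{\Phi_{\nu d}(y_K)}\Big|^2,$$
where $d$ is a random divisor of $Q_0$.

\emph{Step 2: the graph.} Let $\Omega^*\subset\Omega$ consist of the $\varphi(c)$ points $x_a$ with $\gcd(a,c)=1$. Put $\mathcal U=\Omega^*u(M\Z)$ and $\mathcal V=\Omega^*v(M\Z)$. Since $x_au(h)=x_{a+h}$, we have $|\mathcal U|\le c$.

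We claim that also $|\mathcal V|\le c$. Let $a,a'$ be units modulo $c$ whose inverses satisfy $\overline{a'}\equiv\overline a+h\pmod c$, where $M\mid h$. Then
$$x_av(h)x_{a'}^{-1}=\begin{pmatrix}1+ah&(a-a'-aa'h)/c\\ch&1-a'h\end{pmatrix}\in\Gamma_0(M).$$
So $\Omega^*$ meets at most $\gcd(c,M)$ orbits of $v(M\Z)$, and each has at most $c/\gcd(c,M)$ elements. This proves the claim.

For $\alpha\in\mathcal U$, $y\in Y$ and $\beta\in\mathcal V$ put
$$\mu_0(\alpha,y,\beta)=\frac1{H^2}\sum_{x\in\Omega^*}\theta_y(x)\,\#\{0\le h,h'<H:\ \alpha u(Mh)=x=\beta v(Mh')\}.$$
If $x,\alpha,\beta$ are related in this way, then \eqref{slow} and \eqref{comm} give
$$|F^{(j)}(x)-F^{(j)}(\alpha)|+|F'^{(j)}(x)-F'^{(j)}(\beta)|\ll\ell^2M^2He^{-R-\Delta}\ll\eps$$
for small $\delta_1$. We have $Z^{(j)}=F^{(j)}\Phi^{\circ(j)}F'^{(j)}$, so with \eqref{disc} we obtain
\begin{equation}\label{bil}
\varphi(c)\,\E_cZ^{(j)}=\sum_{\alpha,y,\beta}\mu_0(\alpha,y,\beta)F^{(j)}(\alpha)\Theta(y)F'^{(j)}(\beta)+O(c\ell^2\eps).
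\end{equation}

\emph{Step 3: removing irregular vertices.} We have
\begin{align*}
\sum_\beta\mu_0(\alpha,y,\beta)&\le U(\alpha,y):=\frac1H\sum_{0\le h<H}\theta_y(\alpha u(Mh)),\\
\sum_\alpha\mu_0(\alpha,y,\beta)&\le V(\beta,y):=\frac1H\sum_{0\le h<H}\theta_y(\beta v(Mh)).
\end{align*}
Put $\mu=\mu_0/2$ if both $U(\alpha,y)$ and $V(\beta,y)$ are at most $2\m(y)$, and put $\mu=0$ otherwise. Then $\mu$ satisfies the hypotheses of Lemma \ref{trace}. If $U>2\m$ then $U\le2|U-\m|$, and likewise for $V$. Therefore
$$\sum_{\alpha,y,\beta}(\mu_0-2\mu)\le2\sum_{\alpha,y}|U(\alpha,y)-\m(y)|+2\sum_{\beta,y}|V(\beta,y)-\m(y)|.$$
Lemma \ref{blocks} applies to each $\theta_y$ with $\Lambda=e^{O(\lambda)}$, and $|Y|\le e^{O(n\lambda)}$. So the right side is at most $c\,e^{O(n\lambda)-\kappa\Delta/2}$. As $n\lambda=\delta_1\Delta$, we can now fix $\delta_1$ so small that this is at most $c\eps$.

\emph{Step 4: conclusion.} We may thus replace $\mu_0$ by $2\mu$ in \eqref{bil}. Since $|\mathcal U|,|\mathcal V|\le c$, this gives
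$$\varphi(c)\,|\E_cZ^{(j)}|\le2c\|\mathcal T\|+O(c\ell^2\eps),$$
with $\mathcal T$ as in Lemma \ref{trace}. Take expectations and use Lemmas \ref{trace} and \ref{amp}. Since $c/\varphi(c)\le\ell$, $c^{1/K}\le e^{\lambda/8}$ and $\ell^2\eps\le\rho_j$, we find
$$2\rho_j^{1/2}\le\E\,\E_cZ^{(j)}\ll\ell c^{1/K}(\rho_j+\ell^2\eps)\ll\ell e^{\lambda/8}\rho_j.$$
Hence $e^{\lambda/2}\le\rho_j^{-1/2}\ll\ell e^{\lambda/8}$, which is false for large $c$. \qed

\section{Central values of additive twists}\label{central}
The joint cumulant of bounded random variables is
\begin{equation}\label{cum}
\cum(X_1,\ldots,X_n)=\sum_\Pi(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{I\in\Pi}\E\prod_{i\in I}X_i,
\end{equation}
where $\Pi$ runs through the partitions of $\{1,\ldots,n\}$. It is multilinear, and it vanishes if the variables split into two non-empty independent groups. We have $\sum_\Pi|\Pi|!\le2^nn!$. So if two families of variables are bounded by $1$, and all their moments in \eqref{cum} differ by at most $\eps$, then their cumulants differ by at most $n2^nn!\,\eps$. We use these facts without comment.

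The most general form of our result is the following. In this section $\delta,\kappa',C>0$ and the implied constants depend only on $q$ unless otherwise indicated.

\begin{thm}\label{general}
Let $\psi_1,\ldots,\psi_n\in\mathcal C$. There are numbers $A$ and $B_e$, for $e\mid q$, which depend multilinearly on the $\psi_i$ and are bounded by $C^nn!^3$, such that the following holds. For every $c\ge C$ with $(\log c)^{1/6}\ge n$, and $a$ uniform in $(\Z/c\Z)^\times$,
$$\cum\big(S_{\psi_1}(a/c),\ldots,S_{\psi_n}(a/c)\big)=A\log c+B_{\gcd(c,q)}+O\Big(\exp\Big(-\frac{\delta\log c}{n^4\log\log c}\Big)\Big).$$
For $n=1$ we have $A=2\av{\psi_1}$.
\end{thm}

\subsection{The two ends of the geodesic}
Let $r$ be uniform in $\R/q\Z$. Let $b$ be an independent uniform residue modulo $q$ subject to $\gcd(b,c,q)=1$. Let $\sigma\in\Gamma$ represent the coset $(c:-b)$ in $\Gamma_0(q)\backslash\Gamma\cong\mathbb P^1(\Z/q\Z)$. Guided by \eqref{flip}, we model the two ends by the random points
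$$z^-=u(r),\qquad z^+=\sigma u(r)$$
of $\Gamma_0(q)\backslash G$. The law of $z^+$ depends only on $\gcd(c,q)$, because $c$ is a unit multiple of $\gcd(c,q)$ modulo $q$. It is unchanged if $r$ is taken uniform in $[0,1)$, because right multiplication by $u(1)$ replaces $b$ by $b-c$.

\begin{lemma}\label{oneside}
Let $z=z^\pm$, $t\ge0$ and $D>0$. Suppose that no $t_i$ lies in $(t,t+D)$. Then
$$\E\prod_{i=1}^n\psi_i(zg_{t_i})=\E\prod_{t_i\le t}\psi_i(zg_{t_i})\cdot\Big\langle\prod_{t_i>t}\psi_i(\cdot\,g_{t_i})\Big\rangle+O(n^2e^{-\kappa D/5}).$$
\end{lemma}
\begin{proof}
We use Margulis's thickening argument, as in \cite{KM}. Condition on $\sigma$, with $\sigma=1$ for $z^-$. The product over $t_i\le t$ is a function $F(r)$ with Lipschitz constant $O(ne^t)$. The function $F'(x)=\prod_{t_i>t}\psi_i(xg_{t_i-t-D})$ is $O(n)$-forward.

Put $\eps=e^{-\kappa D/5}$, which we may assume small. Let $P$ be the group of lower triangular elements of $G$. Choose a smooth probability density $\omega$ on $P$, supported within $\eps$ of the identity, of size $O(\eps^{-2})$ and with derivatives $O(\eps^{-3})$. The map $(r,p)\mapsto\sigma u(r)p$ embeds $\R/q\Z\times\operatorname{supp}\omega$ in $\Gamma(q)\backslash G$. Let $\widetilde F$ be the function that vanishes off the image and equals a constant times $F(r)\omega(p)$ on it, normalized so that
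$$\av{\widetilde F\Psi}=\E\int F(r)\Psi(\sigma u(r)p)\omega(p)\,dp\qquad\text{for all }\Psi.$$
By \eqref{comm}, $\av{\widetilde F\cdot F'(\cdot\,g_{t+D})}$ differs from the left side of the lemma by $O(n\eps)$. Also $\eps^2\widetilde F(\cdot\,g_{-t})$ is a bounded multiple of an $O(n/\eps)$-backward function. By Lemma \ref{mixing},
$$\av{\widetilde F\cdot F'(\cdot\,g_{t+D})}=\E F\cdot\av{F'}+O(n^2\eps^{-4}e^{-\kappa D}).\qedhere$$
\end{proof}

For $t\in\R^n$, let $\K^-(t)$, $\K^+(t)$ and $\K^0(t)$ be the joint cumulants of the families
$$\psi_i(z^-g_{t_i}),\qquad\psi_i(z^+g_{t_i}w),\qquad\psi_i(xg_{t_i})\qquad(1\le i\le n)$$
respectively, where $x$ is uniformly distributed in $\Gamma_0(q)\backslash G$. The function $\K^0$ is unchanged when the same number is added to all the $t_i$. Put
$$\D^-(t)=\K^-(t)-1_{t_1>0}\,\K^0(t),\qquad\D^+(t)=\K^+(t)-1_{t_1>0}\,\K^0(-t).$$
We write $\|t\|=\max_i|t_i|$ and $\operatorname{diam}t=\max_{i,i'}|t_i-t_{i'}|$.

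\begin{lemma}\label{model}
We have
$$|\K^0(t)|\le C^nn!\,e^{-\kappa'(\operatorname{diam}t)/n},\qquad|\D^\pm(t)|\le C^nn!\,e^{-\kappa'\|t\|/n}.$$
\end{lemma}
\begin{proof}
If the $t_i$ are not all equal, two consecutive ones are at least $(\operatorname{diam}t)/n$ apart. By Lemma \ref{mixing} all the moments factor across this gap, up to the error given there. This proves the first bound.

For the second it suffices to treat $\D^-$ with $z^-$ replaced by either $z^\pm$, since $\psi_i(\cdot\,w)\in\mathcal C$ and $g_tw=wg_{-t}$. Suppose first that some $t_i\le-\|t\|/2$. Then $|\psi_i(z^\pm g_{t_i})|\le e^{-\|t\|/2}$, so $\K^-(t)$ satisfies the bound. If $t_1>0$, then $\operatorname{diam}t\ge\|t\|/2$, so $\K^0(t)$ satisfies it too.

Otherwise $\max_it_i=\|t\|$, and $[0,\|t\|]$ contains an open interval of length $\|t\|/(n+1)$ that contains no $t_i$. Apply Lemma \ref{oneside} to every subfamily. If all the $t_i$ lie to the right of the interval, then $t_1>0$ and $\K^-(t)-\K^0(t)$ satisfies the bound. If not, there are points on both sides of it, and $\K^-(t)$ and $\K^0(t)$ each satisfy the bound.
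\end{proof}

\subsection{The cumulants}
Let $\K_c(s)$ be the joint cumulant of the $\psi_i(x_ag_{s_i})$, with $a$ uniform in $(\Z/c\Z)^\times$. We write $\ell\pm s$ for the vector with entries $\ell\pm s_i$.

\begin{prop}\label{density}
For $n\le\ell^{1/6}$ and all $s\in\R^n$,
$$\K_c(s)=1_{|s_1|<\ell}\,\K^0(s)+\D^-(\ell+s)+\D^+(\ell-s)+O\big(C^nn!\,e^{-\delta\ell/(n^4\log\ell)}\big).$$
\end{prop}
\begin{proof}
Let $\Delta$ be as in \eqref{par}. By the pigeonhole principle there is an interval $(R,R+\Delta)\subset[\ell/200,\ell/100]$ that contains no $|s_i|$. Call an index $i$ \emph{early} if $s_i<-R$, \emph{central} if $|s_i|\le R$, and \emph{late} if $s_i>R$.

Fix a subset of the indices. Let $F$, $\Phi$ and $F'$ be the products of the functions $\psi_i(\cdot\,g_{s_i})$ over its early, central and late members. Then \eqref{slow} holds by \eqref{comm}. Theorem \ref{key} gives
$$\E_c[F\Phi F']=\av\Phi\,\E_c[FF']+O\big(e^{-\delta\ell/(n^4\log\ell)}\big).$$
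By \eqref{flip}, $F(x_a)$ is a function of $a/c$, and $F'(x_a)$ is a function of $a^*/c\in[0,1)$ and of $a^*$ modulo $q$. These functions have total variation $O(nc^{1-1/200})$. Theorem \ref{KimLee} therefore gives $\E_c[FF']=\E_cF\cdot\E_cF'+O(c^{-\delta})$.

Let $\gcd(b,c,q)=1$ and $0\le r\le1$. By M\"obius inversion, the number of positive integers $a^*\le rc$ that are coprime to $c$ and congruent to $b$ modulo $q$ is
$$\frac{rc}q\prod_{p\mid c,\ p\nmid q}\Big(1-\frac1p\Big)+O(c^{1/1000}).$$
Partial summation now shows that
$$\E_cF'=\E\prod_{i\text{ late}}\psi_i(z^+g_{\ell-s_i}w)+O(c^{-1/300}).$$
In the same way $\E_cF=\E\prod_{i\text{ early}}\psi_i(z^-g_{\ell+s_i})+O(c^{-1/300})$. Here the products run over the chosen subset.

Thus all the moments agree, up to a negligible error, with those of three independent groups of variables. Up to the error in the proposition, $\K_c(s)$ equals $\K^-(\ell+s)$, $\K^0(s)$ or $\K^+(\ell-s)$ if the indices are all early, all central or all late, and it equals $0$ otherwise.

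By Lemma \ref{model}, $\D^-(\ell+s)$ is negligible unless all indices are early, and $\D^+(\ell-s)$ is negligible unless all are late. If indices of two types occur, then $\operatorname{diam}s\ge\Delta$ and $\K^0(s)$ is negligible. The formula follows in each case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By multilinearity the cumulant equals $\int_{\R^n}\K_c(s)\,ds$. The main terms of Proposition \ref{density} integrate to $A\ell+B_{\gcd(c,q)}$, where
$$A=2\int_{\R^{n-1}}\K^0(0,t_2,\ldots,t_n)\,dt_2\cdots dt_n,\qquad B_{\gcd(c,q)}=\int_{\R^n}\big(\D^-(t)+\D^+(t)\big)\,dt.$$
Both numbers are at most $C^nn!^3$ in size, by Lemma \ref{model} and the bound
$$\int_{\R^n}e^{-\kappa'\|t\|/n}dt=n!\,(2n/\kappa')^n\le C^nn!^2.$$

On the cube $\|s\|\le2\ell$ we integrate the error term, which costs a factor $(4\ell)^n$. Outside the cube, \eqref{decay} and \eqref{cum} show that $\K_c$ contributes at most $(C\ell)^nn!\,e^{-\ell}$. There each main term is at most $C^nn!\,e^{-\kappa'\|s\|/(2n)}$ by Lemma \ref{model}, so the main terms contribute at most $C^nn!^3e^{-\kappa'\ell/(2n)}$. Since $n\le\ell^{1/6}$, we have $n\log\ell=o(\ell/(n^4\log\ell))$. All the factors $C^n$, $n!$ and $\ell^n$ are therefore absorbed by decreasing $\delta$.
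\end{proof}

\subsection{The moments}
Write $X=L(f,a/c,k/2)$. By \eqref{period}, Theorem \ref{general} applies to the joint cumulants of $X$ and $\overline X$. We display the dependence of $A$ on its arguments, and note that $A(\psi_f)=0$. Hence
$$\E_c|X|^2=A(\psi_f,\overline{\psi_f})\ell+O_f(1),\qquad\E_cX^2=A(\psi_f,\psi_f)\ell+O_f(1).$$
Nordentoft \cite[Section 5.4]{No} proved that, over all reduced fractions $a/c\in(0,1)$ with $q\mid c$ and $c\le x$, the mean of $|X|^2$ is $(2C_f+o(1))\log x$ and the mean of $X^2$ is $O_f(1)$. Averaging our two formulas and comparing, we get
\begin{equation}\label{slope}
A(\psi_f,\overline{\psi_f})=2C_f,\qquad A(\psi_f,\psi_f)=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{moments}]
A moment is the sum, over all partitions of its factors, of the product of the cumulants of the blocks. By Theorem \ref{general} each cumulant is a linear function of $\ell$ up to $O(c^{-\delta/\log\log c})$. This linear function is constant for a block of size one. So the moment is a polynomial in $\ell$ of degree at most $(m+n)/2$, up to an error of the same form. For $m=n$ the coefficient of $\ell^n$ comes from the partitions into pairs. By \eqref{slope}, only the $n!$ partitions that pair each $X$ with an $\overline X$ contribute, and each gives $(2C_f)^n$.
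\end{proof}

\subsection{Expansion around the normal distribution}
\begin{proof}[Proof of Theorem \ref{main}]
Constants may now depend on $f$. Regard $W=X/(C_f\ell)^{1/2}$ as a random vector in $\R^2$, and put $n_0=2\lfloor\ell^{1/6}/2\rfloor$. Let $\xi\in\R^2$ with $|\xi|\le\ell^{1/20}$. By Theorem \ref{general}, for $n\le n_0$ the $n$th cumulant of $\xi\cdot W$ is
$$\kappa_n=\ell^{1-n/2}\alpha_n(\xi)+\ell^{-n/2}\beta_n(\xi)+O\big((C|\xi|)^n\ell^{-n/2}e^{-\ell^{1/4}}\big).$$
Here $\alpha_n,\beta_n$ are real homogeneous polynomials of degree $n$, bounded by $(C|\xi|)^nn!^3$. They depend only on $f$ and $\gcd(c,q)$. We have $\alpha_1=0$, and $\alpha_2=|\xi|^2$ by \eqref{slope}.

Put $\mathcal L(z)=\sum_{n\le n_0}\kappa_nz^n/n!$, and let $|z|\le\ell^{1/60}$. The bounds $O(\ell\,n!^2(C|z\xi|/\sqrt\ell)^n)$ for its terms decrease geometrically, because $n_0^2|z\xi|/\sqrt\ell\le\ell^{-1/10}$. So the terms with $n\ge3$ contribute $O(1)$, and $|\mathcal L(z)|\le\ell^{2/15}$. By Cauchy's estimate, the $n$th Taylor coefficient of $e^{\mathcal L(z)}$ is at most $\exp(\ell^{2/15})\ell^{-n/60}$.

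For $n\le n_0$ this coefficient equals $\E_c(\xi\cdot W)^n/n!$. Since $n_0$ is even, Taylor's formula with remainder of order $n_0$ gives
$$\E_ce^{i\xi\cdot W}=e^{\mathcal L(i)}+O\big(\exp(\ell^{2/15})\ell^{-n_0/60}\big)=e^{\mathcal L(i)}+O\big(\exp(-\ell^{1/6})\big).$$
The same geometric decay shows that
$$\mathcal L(i)=-\frac{|\xi|^2}2+\sum_{j=1}^{J-1}\ell^{-j/2}\Big(\frac{\alpha_{j+2}(i\xi)}{(j+2)!}+\frac{\beta_j(i\xi)}{j!}\Big)+O_J\big(\ell^{-J/2}(1+|\xi|)^{J+2}\big).$$
As $\ell^{-1/2}(1+|\xi|)^3$ is small, we may exponentiate and obtain
$$\E_ce^{i\xi\cdot W}=e^{-|\xi|^2/2}\Big(1+\sum_{j=1}^{J-1}\ell^{-j/2}q_j(i\xi)\Big)+O_J\big(\ell^{-J/2}(1+|\xi|)^{3J}\big).$$
The $q_j$ are real polynomials of degree at most $3j$ that do not depend on $J$.

Let $P_j$ be the real polynomial for which $\int e^{i\xi\cdot z}P_j(z)\,d\mathcal N(z)=e^{-|\xi|^2/2}q_j(i\xi)$. It has the same degree as $q_j$. Write $h(z)=\int\widehat h(\xi)e^{i\xi\cdot z}d\xi$ with $\widehat h$ a Schwartz function, and integrate the last formula against $\widehat h$. The range $|\xi|>\ell^{1/20}$ contributes $O_{h,J}(\ell^{-J/2})$ to both sides. This proves the theorem.
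\end{proof}

\section{Applications to $L(f\otimes\chi,1/2)$}\label{app}
\begin{proof}[Proof of Corollary \ref{wide}]
Put $X(a)=L(f,a/p,k/2)$. For a primitive character $\chi$ modulo $p$, the Birch--Stevens formula (see \cite[Section 6]{No}) reads
$$\sum_{a\bmod p}\overline\chi(a)X(a)=\tau(\overline\chi)L(f\otimes\chi,1/2).$$
By Fourier inversion,
$$X(a)-\E_pX=\frac1{p-1}\sum_{\chi\text{ primitive}}\chi(a)\tau(\overline\chi)L(f\otimes\chi,1/2).$$
The coefficients of $f$ are real, so $\overline{X(a)}=X(-a)$. By orthogonality, the left side of the corollary is therefore
$$\E_p\big[(X-\E_pX)^m\,\overline{(X-\E_pX)}^{\,n}\big].$$
The Hecke relation at $p$ gives
$$\E_pX=\frac{a_f(p)p^{1-k/2}-2}{p-1}\,L(f,0,k/2)\ll_fp^{-1/2},$$
by Deligne's bound. We expand the product and apply Theorem \ref{moments} to each term. The terms involving $\E_pX$ contribute $O(p^{-1/2}(\log p)^{m+n})$, and the corollary follows.
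\end{proof}

\end{document}
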